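\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\C{{\mathcal C}}
\def\M{{\mathcal M}}
\def\nat{{\mathbb N}}
\def\que{{\mathbb Q}}
\def\zed{{\mathbb Z}}
\def\sign{\operatorname{sign}}
\def\End{\operatorname{End}}
\def\wtilde{\widetilde}
\begin{document}
\title{Unsolvable problems about the 4-genus of classical links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns two invariants of an oriented link $L\subset S^3$ that are
defined by the surfaces it bounds in $B^4$. A \emph{surface} in a 4-manifold
will be compact, oriented, properly embedded, topologically locally flat and
without closed components. The \emph{4-ball Euler characteristic} $\chi_4(L)$
is the largest Euler characteristic of a surface in $B^4$ with oriented
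boundary $L$. When the linking numbers of $L$ vanish, the \emph{4-genus}
$g_4(L)$ is the least total genus of such a surface with one component for
each component of $L$. For a knot, each of these is equivalent to the
topological slice genus. We ask whether they can be computed from a diagram,
and show that they cannot.

\begin{thm}\label{thm:main}
There is an integer $g$ such that no algorithm can decide, given a diagram of
a 2-component link $L$ with linking number zero, whether $g_4(L)\le g$. Nor can
an algorithm decide whether $\chi_4(L)\ge 2-2g$. In particular, neither $g_4$
nor $\chi_4$ is computable.
\end{thm}

The analogous problem in dimension 3 is solvable: the Seifert genus can be
found by normal surface theory \cite{Ha}, \cite{Sch}. In dimension 4, the
strongest earlier result we know is due to de Mesmay, Rieck, Sedgwick and
Tancer \cite{MRST}, who proved that computing the 4-ball Euler characteristic
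of a link is NP-hard. As far as we know, it has remained open whether $g_4$ and
$\chi_4$ can be computed at all. The known unsolvability results for
4-manifolds, from Markov's theorem to the recent papers \cite{KLR} and
\cite{DKLR}, have a 4-dimensional object as input, and a complicated group can
be built into that object. Our input is a classical link, whose group has
solvable word problem. The complicated group has to be forced on every surface
of small genus that the link might bound.

Fix disjoint recursively enumerable sets $\A,\B\subset\nat$ that are
\emph{recursively inseparable}: no recursive set contains $\A$ and misses $\B$
(see \cite{Ro}). Theorem~\ref{thm:main} is an immediate consequence of the
following statement.

\begin{thm}\label{thm:links}
There are an integer $g$ and a computable sequence of diagrams of 2-component
links $L_k$, each with linking number zero and an unknotted component, such
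that
\begin{itemize}
\item[(1)] if $k\in\A$, then $L_k$ bounds the disjoint union of a disk and a
connected surface of genus $g$;
\item[(2)] if $k\in\B$, then $\chi_4(L_k)<2-2g$.
\end{itemize}
\end{thm}

The plan of the proof comes from Gonz\'alez-Acu\~na, Gordon and Simon
\cite{GGS}. To show that the knotting problem is unsolvable in high dimensions,
they effectively embed a group with unsolvable word problem in the group of a
fixed codimension~2 submanifold. They then do surgery on a curve that depends
on a word $w$, in such a way that the result is standard if $w=1$. We do the
same with a fixed ribbon surface in $B^4$ and a curve in $S^3$. From \cite{GGS}
we also take the use of Wirtinger presentations and Pontrjagin products to
control $H_2$, and the device of making relators central instead of trivial.

The new difficulty is that the link may bound surfaces unrelated to the fixed
one. A surface of genus $g$ has room for only $2g$ relations in the nilpotent
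quotients of its group. We use signatures to force $2g$ prescribed relations,
and we choose them so that they take up all the room. The nilpotent quotients
are then the same for every surface of genus $g$, and the word $w$ can be
tested in them.

Several other ideas are borrowed. Inseparability theorems for finite quotients
are due to Gurevich \cite{Gu}, Slobodskoi \cite{Sl} and, in the nilpotent case,
Kharlampovich \cite{Kh}; Bridson and Wilton \cite{BW} applied Slobodskoi's
theorem to geometry. We need torsion-free nilpotent quotients and give a direct
proof. Infection by knots of large signature is the method of Cochran, Orr and
Teichner \cite{COT2}, and was applied to genus bounds by Cha \cite{Cha}.
Covering links were used by Cochran and Orr \cite{CoO}. The surfaces in part
(1) are obtained from a theorem of Freedman, in the manner of Cochran, Friedl
and Teichner \cite{CFT}.

We do not settle the corresponding questions for knots or for smooth surfaces,
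nor the case $g=0$.

Section~2 collects the facts about links that we use. In Section~3 we construct
a group in which $\A$ and $\B$ are encoded by words, and in Section~4 we pass
to a Wirtinger presentation with independent relators. The links $L_k$ are
defined in Section~5. Parts (1) and (2) of Theorem~\ref{thm:links} are proved
in Sections~6 and~7.

\section{Ribbon surfaces, infection and signatures}

In a group we write $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$. A \emph{unipotent
representation} is a homomorphism to the group of upper unitriangular
$n\times n$ matrices over $\que$, for some $n$. If $a$ and $b$ commute in $G$,
the homomorphism $\zed^2\to G$ that they define gives a class in $H_2(G)$,
their \emph{Pontrjagin product}. Its image in the second rational homology
$\bigwedge^2H_1(G;\que)$ of the abelianization is $a\wedge b$.

Locally flat surfaces in 4-manifolds have normal bundles
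\cite[Section~9.3]{FQ}, so we may speak of their exteriors and branched covers.
Suppose $W$ is a compact 4-manifold with the $\zed/2$-homology of a point, and
$X$ is the exterior of a surface $\Sigma\subset W$. With coefficients in
$\zed/2$ or $\que$, the Thom isomorphism gives
\begin{equation}\label{eq:duality}
H_1(X)\cong H_0(\Sigma),\qquad H_2(X)\cong H_1(\Sigma),
\end{equation}
and the meridians of the components of $\Sigma$ form a basis of $H_1(X)$.

\subsection*{Ribbon surfaces}
Take disjoint disks in $S^3$, and let $x_1,\ldots,x_n$ be the meridians of
their boundaries. A path missing these boundaries \emph{reads} a word in the
$x_i$ as it crosses the disks. Attach disjoint bands to the boundaries,
compatibly with orientations, allowing the bands to pass through the disks.
Pushing the disks, and then the bands, into $B^4$ gives a smooth \emph{ribbon
surface} $\Sigma$. We use the following standard facts (see
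\cite[Sections~6.2 and 6.3]{GS} and \cite{AK}).

\begin{itemize}
\item[(R1)] The group $\pi_1(B^4-\Sigma)$ has a Wirtinger presentation with
generators $x_1,\ldots,x_n$. A band from the $i$th disk to the $j$th whose core
reads $u$ gives the relation $x_i^u=x_j$. A loop in $S^3$ that misses the bands
and the boundaries of the disks represents the word it reads.
\item[(R2)] The group $\pi_1(B^4-\Sigma)$ is the quotient of
$\pi_1(S^3-\partial\Sigma)$ obtained by killing the \emph{linking circle} of
each band, that is, a small unknot going once around the band.
\item[(R3)] The double cover of $B^4$ branched along $\Sigma$ is obtained from
the double cover branched along the disks, a boundary connected sum of $n-1$
copies of $S^1\times B^3$, by adding one 2-handle for each band. The handle is
attached along the preimage of the core of the band and framed by the preimage
of the band.
\end{itemize}

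\subsection*{Infection}
Let $\eta$ be a framed link in an oriented 3-manifold $M$, and let $J$ be a
knot with exterior $E_J$. Replace a tubular neighborhood of each component of
$\eta$ by an oriented copy of $E_J$, so that the meridian and longitude of $J$
go to the longitude and meridian, respectively, of that component. The result
$M'$ is the \emph{infection} of $M$ by $J$ along $\eta$. Killing the commutator
subgroups of the copies of $\pi_1(E_J)$ gives a surjection
$\pi_1(M')\to\pi_1(M)$. A nilpotent quotient of a knot group is cyclic, so
\emph{every homomorphism from $\pi_1(M')$ to a nilpotent group factors through
$\pi_1(M)$.}

Suppose $\eta$ is a 0-framed unlink in $S^3$, disjoint from a link $L$. Then
the infected manifold is again $S^3$, and $L$ becomes a link $L(\eta,J)$. It is
obtained by choosing disjoint disks bounded by $\eta$ and tying the strands
that cross each disk into the knot $J$, without twisting. Linking numbers and
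0-framings are unchanged. If each component of $\eta$ has total linking number
zero with $L$, then $L$ has a Seifert surface missing $\eta$, and its Seifert
matrix is unchanged too. In that case $L$ and $L(\eta,J)$ have the same
signature $\sigma$.

\begin{thm}[Freedman \cite{F2}; see also \cite{FT}]\label{thm:Freedman}
An untwisted Whitehead double of a boundary link, with clasps of either sign,
bounds disjoint locally flat disks in $B^4$.
\end{thm}

\subsection*{Signatures}
The next statement is a form of Murasugi's inequality \cite{Mu}, \cite{KT}. We
recall the proof because we need it in homology balls.

\begin{lem}\label{lem:Murasugi}
Let $W$ be a compact oriented topological 4-manifold with boundary $S^3$ and
with the $\zed/2$-homology of a point. If $L$ bounds a surface
$\Sigma\subset W$, then the double cover $V$ of $W$ branched along $\Sigma$ has
signature $\sigma(L)$, and $|\sigma(L)|\le b_1(\Sigma)$.
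\end{lem}

\begin{proof}
Glue $(W,\Sigma)$ to a 4-ball containing a pushed-in Seifert surface for $L$.
This gives a closed oriented surface in a rational homology sphere. By the
$G$-signature theorem \cite[Section~14B]{Wa}, its double branched cover has
signature zero. Hence $\sign V=\sigma(L)$ by additivity. Let $X$ be the
exterior of $\Sigma$. The part of $H_2(V;\que)$ fixed by the covering
involution is $H_2(W;\que)=0$. The remaining part is the second homology of $X$
with coefficients in $\que$ twisted by a sign. By universal coefficients its
dimension is at most $\dim H_2(X;\zed/2)$, which is $b_1(\Sigma)$ by
\eqref{eq:duality}.
\end{proof}

Let $M$ be a closed oriented 3-manifold, $P$ a finite group, and
$\varphi:\pi_1(M)\to P$ a homomorphism. The von Neumann invariant
$\rho(M,\varphi)$ has the following properties.

\begin{itemize}
\item[(S1)] If $M$ bounds a compact oriented topological 4-manifold $X$ over
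which $\varphi$ extends, and $X_\varphi$ is the associated $|P|$-fold cover,
then $\rho(M,\varphi)=|P|^{-1}\sign X_\varphi-\sign X$
\cite[Section~5]{COT1}.
\item[(S2)] There is a constant $C$, depending only on $M$, with
$|\rho(M,\varphi)|\le C$ for all $P$ and $\varphi$ \cite{ChG}.
\item[(S3)] Let $M'$ be the infection of $M$ by $J$ along
$\eta_1\cup\cdots\cup\eta_r$, let $\varphi'$ be the induced homomorphism on
$\pi_1(M')$, and let $d_i$ be the order of $\varphi(\eta_i)$. Then, up to an
overall sign fixed by the orientation conventions,
$$\rho(M',\varphi')-\rho(M,\varphi)
=\sum_{i=1}^r\frac1{d_i}\sum_{\omega^{d_i}=1}\sigma_J(\omega),$$
where $\sigma_J$ is the Levine--Tristram signature function
\cite[Proposition~3.2]{COT2}, \cite[Lemma~2.3]{CHL}, \cite[Lemma~8.7]{CO}.
\end{itemize}

\section{Inseparable sets of words}

In this section we encode $\A$ by trivial words in a finitely presented group,
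and $\B$ by words that survive in unipotent representations.

\begin{prop}\label{prop:H}
There are a finitely presented group $H$, a generator $\kappa$ of $H$, and a
computable sequence of words $w_k$ such that
\begin{itemize}
\item[(1)] if $k\in\A$, then $w_k=1$ in $H$;
\item[(2)] if $k\in\B$, then $[w_k,\kappa]$ has non-trivial image under some
unipotent representation of $H$.
\end{itemize}
\end{prop}

We first prove a version for modules. Consider a deterministic machine with two
stacks, a finite alphabet $S$, a finite set of states, and a counter that
records the number of steps taken. Let $\M=S^*\times S^*\times\nat$, where
$S^*$ is the free monoid on $S$. A \emph{configuration} is a symbol $qm$, with
$q$ a state and $m\in\M$. An \emph{instruction} has the form
$$q(a,b,0)\longrightarrow q'(u,v,1)\qquad(a,b\in S,\ u,v\in S^*),$$
and takes $q(a,b,0)m$ to $q'(u,v,1)m$ for every $m\in\M$. There is at most one
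instruction for each triple $(q,a,b)$.

Such machines simulate Turing machines, with the two stacks holding the two
halves of the tape. So we can fix one that has two states $q_\A,q_\B$ to which
no instruction applies, and a computable sequence of configurations $\xi_k$,
such that $\xi_k$ leads to the state $q_\A$ if $k\in\A$ and to the state $q_\B$
if $k\in\B$.

Let $\Gamma$ be the direct product of the free group on letters $\alpha_a$
$(a\in S)$, the free group on letters $\beta_a$ $(a\in S)$, and an infinite
cyclic group $\langle\kappa\rangle$. Map $\M$ multiplicatively to $\zed\Gamma$
by
$$(a,\emptyset,0)\mapsto\alpha_a-1,\qquad(\emptyset,a,0)\mapsto\beta_a-1,
\qquad(\emptyset,\emptyset,1)\mapsto\kappa-1.$$
Let $V$ be the right $\zed\Gamma$-module generated by the states, with the
relation $q_\A=0$ and one relation $q(a,b,0)=q'(u,v,1)$ for each instruction.
Each configuration defines an element of $V$.

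\begin{lem}\label{lem:module}
If $k\in\A$, then $\xi_k=0$ in $V$. If $k\in\B$, there are a finite-dimensional
$\que$-vector space $\bar V$, on which $\Gamma$ acts by unitriangular matrices,
and a $\Gamma$-homomorphism $V\to\bar V$ that does not kill $\xi_k(\kappa-1)$.
\end{lem}

\begin{proof}
A step of the machine does not change the element of $V$. This proves the first
assertion.

Let $k\in\B$. The element $\xi_k(\kappa-1)$ is defined by the configuration
$\xi$ obtained from $\xi_k$ by adding 1 to the counter. It leads to a
configuration $\xi_\infty$ with state $q_\B$. Let $\C$ be the set of
configurations that lead to $\xi_\infty$ in zero or more steps. Every step
increases the counter, and a configuration has only finitely many immediate
predecessors, so $\C$ is finite. No member of $\C$ has state $q_\A$. Since the
machine is deterministic and stops at $\xi_\infty$, two configurations related
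by a step are both in $\C$ or both outside it.

Give $(u,v,n)\in\M$ the length $|u|+|v|+n$, and let $\ell$ bound the lengths
that occur in $\C$. Let $\bar V$ be the space of functions $f:\M\to\que$ that
vanish on elements of length greater than $\ell$. The monoid $\M$ acts on the
right by $(fm)(m')=f(mm')$, and each of its generators lowers the maximal
length of the support. Let $\alpha_a$, $\beta_a$ and $\kappa$ act as the
identity plus the corresponding generator of $\M$. This is a unitriangular
action of $\Gamma$.

Send the state $q$ to the function whose value at $m$ is 1 if $qm\in\C$ and 0
otherwise. By the properties of $\C$ just noted, the relations of $V$ are
respected. The image of $\xi$ takes the value 1 at the identity of $\M$.
\end{proof}

To put $V$ into a finitely presented group we use commutator relations like
those among elementary matrices (compare \cite{Ab}).

\begin{proof}[Proof of Proposition~\ref{prop:H}]
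Let $\Gamma'$ be a second copy of $\Gamma$, with $\gamma'$ corresponding to
$\gamma$. Adjoin to $\Gamma\times\Gamma'$ a generator $b$, and two generators
$c_q,d_q$ for each state $q$. For all states $p,q$ and all generators $\gamma$
of $\Gamma$, impose the relations
\begin{itemize}
\item[(i)] $[b,\gamma\gamma']=[c_q,\gamma']=[d_q,\gamma]=1$,
\item[(ii)] $[c_q,b]=[c_q,d_p]=1$ and $c_q=[d_q,b]$.
\end{itemize}
Then (i) holds for every $\gamma\in\Gamma$. Hence $b^\gamma=b^{(\gamma')^{-1}}$,
and this element commutes with $c_q$. It follows that
$c_p^\gamma=[d_p,b^\gamma]$ commutes with $c_q$. So the elements $c_q^\gamma$
generate an abelian group, and $q\gamma\mapsto c_q^\gamma$ defines a
homomorphism from the free $\zed\Gamma$-module on the states. Let $H$ be
obtained by also killing the images of the finitely many relators of $V$. We
get a $\Gamma$-equivariant homomorphism $V\to H$. Let $w_k$ be a word for the
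image of $\xi_k$, found by expanding $\xi_k$ as an integral combination of the
elements $q\gamma$. Then (1) holds, and $[w_k,\kappa]$ is the image of
$\xi_k(\kappa-1)$.

For $k\in\B$, take $\bar V$ from Lemma~\ref{lem:module}, and write $\bar q$ for
the image of $q$. Let $H$ act on the right on $\bar V\oplus\bar V$ by affine
maps:
$$(f,f')\gamma=(f\gamma,f'),\qquad(f,f')\gamma'=(f,f'\gamma),\qquad
(f,f')b=(f+f',f'),$$
while $c_q$ and $d_q$ translate by $(\bar q,0)$ and $(0,\bar q)$. Relations (i)
and (ii) hold. An element of $V$ acts by translating the first coordinate by
its image in $\bar V$. So the remaining relations hold, and $[w_k,\kappa]$ acts
non-trivially. The associated linear action on $\bar V\oplus\bar V\oplus\que$
is unitriangular in a suitable basis.
\end{proof}

\section{Wirtinger presentations with independent relators}

We now replace $H$ by a group whose relators are commutators with linearly
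independent Pontrjagin products. If $u$ is a word, $\hat u$ denotes the word
obtained by replacing each letter by its square. The squares will be needed for
the signature calculation in Section~5.

\begin{lem}\label{lem:G1}
There are a presentation
$$G_1=\langle z_1,\ldots,z_d:[z_{i_j},\hat p_j],\ 1\le j\le 2g\rangle,$$
where the $p_j$ are words in the $z_i$, and a computable sequence of words
$v_k$, each a commutator, such that
\begin{itemize}
\item[(1)] the $2g$ elements $z_{i_j}\wedge p_j$ of $\bigwedge^2\que^d$ are
linearly independent;
\item[(2)] if $k\in\A$, then $v_k=1$ in $G_1$;
\item[(3)] if $k\in\B$, then $v_k$ has non-trivial image under some unipotent
representation of $G_1$.
\end{itemize}
\end{lem}

\begin{proof}
Write $H=\langle y_1,\ldots,y_n:r_1,\ldots,r_m\rangle$ with $y_1=\kappa$. We
adapt Mihailova's construction \cite{Mi}. Let $G_0$ have generators $y_i,y_i'$
$(1\le i\le n)$, $e_j$ $(1\le j\le m)$ and $s$, and, for all $i,l,j$, the
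relators
\begin{itemize}
\item[(i)] $[y_i,y_l']$, $[e_j,y_i]$, $[e_j,y_i']$,
\item[(ii)] $[s,y_iy_i']$, $[s,r_je_j]$.
\end{itemize}
Each relator has the form $[z,p]$ with $z$ a generator. The corresponding
elements $z\wedge p$ are linearly independent; the letters $e_j$ are there to
ensure this. If the number of relators is odd, add two more generators and
their commutator as a relator. Put $\omega_k=[w_k,y_1]$, a word in the $y_i$.

Suppose $k\in\A$. Let $Z$ be the centralizer of $s$ in $G_0$. It contains
$y_iy_i'$ and $r_je_j$. Conjugating the latter by products of the former, we
see that it contains $r_j^ue_j$ for every word $u$ in the $y_i$. Now $w_k$ is
freely equal to a product of conjugates of the $r_j^{\pm1}$. So $Z$ contains
$w_ke$ for some word $e$ in the $e_j$. By (i) it then contains
$[w_ke,y_1y_1']=\omega_k$. Thus $[s,\omega_k]=1$ in $G_0$.

Suppose $k\in\B$. Let $\theta$ be a unipotent representation of $H$, on a space
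$Y$, with $\theta(\omega_k)\ne1$. Let $G_0$ act on the right on $\End(Y)$ by
$$T\cdot y_i=T\theta(y_i),\qquad T\cdot y_i'=\theta(y_i)^{-1}T,\qquad
T\cdot s=T+I,$$
with the other generators acting trivially. Since $y_iy_i'$ fixes $I$ and $r_j$
acts trivially, the relations hold. The element $[s,\omega_k]$ is translation
by $\theta(\omega_k)-I\ne0$. This affine action gives a unipotent
representation of $G_0$ in which $[s,\omega_k]$ survives.

Define $G_1$ by replacing each relator $[z,p]$ of $G_0$ by $[z,\hat p]$, and
put $v_k=[s^2,\hat\omega_k]$. Squaring the generators defines a homomorphism
$G_0\to G_1$, which proves (2). A rational unitriangular matrix $T$ has the
unitriangular square root $\exp(\frac12\log T)$, and this root commutes with
every matrix that commutes with $T$. So any unipotent representation of $G_0$
factors through $G_1$, which proves (3).
\end{proof}

Next we reduce the number of generators to two. Given words $u_1,\ldots,u_{2g}$
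in letters $x_a$ $(a\in\zed)$, let $u_{j,a}$ be obtained from $u_j$ by adding
$a$ to all subscripts. For a positive integer $N$, put
\begin{align*}
G&=\langle t,x:[x,u_j],\ 1\le j\le2g\rangle,\qquad\text{where }x_a=x^{t^a},\\
\wtilde G&=\langle x_a\ (a\in\zed/N):[x_a,u_{j,a}],\ 1\le j\le2g,\
a\in\zed/N\rangle.
\end{align*}

\begin{prop}\label{prop:G}
There are words $u_1,\ldots,u_{2g}$ in the squares $x_a^2$, an integer $N$ that
is a power of $2$, and a computable sequence $v_k$ of commutators of words in
the $x_a$, such that
\begin{itemize}
\item[(1)] the $2gN$ elements $x_a\wedge u_{j,a}$ of
$\bigwedge^2H_1(\wtilde G;\que)$ are linearly independent;
\item[(2)] if $k\in\A$, then $v_k=1$ in $G$;
\item[(3)] if $k\in\B$, then $v_k$ has non-trivial image under some unipotent
representation of $\wtilde G$.
\end{itemize}
\end{prop}

\begin{proof}
Let $N=2^{d+1}$ and $I=\{2,4,\ldots,2^d\}\subset\zed/N$. The differences
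$2^i-2^l$, for $1\le i,l\le d$ and $i\ne l$, are distinct modulo $N$. So two
different translates of $I$ have at most one element in common.

Substitute $x_{2^i}$ for $z_i$ in the relators of $G_1$ and in the words $v_k$
of Lemma~\ref{lem:G1}. After a shift of subscripts, the $j$th relator has the
form $[x_0,u_j]$; this defines $u_j$. The substitution gives a homomorphism
$G_1\to G$, which proves (2).

The relators of $\wtilde G$ consist of the $N$ translates of the relators of
$G_1$. The Pontrjagin products of those translated by $b$ are linearly
independent, and lie in the span of the $x_a\wedge x_{a'}$ with $a,a'\in I+b$.
For different $b$ these spans involve disjoint sets of basis vectors. This
proves (1).

Given a representation $\theta$ of $G_1$, send $x_{2^i}$ to $\theta(z_i)$ and
all other $x_a$ to 1. The untranslated relators are killed. Any other relator
is a commutator in which at most one letter has non-trivial image, so it is
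killed too. Hence $\theta$ factors through $\wtilde G$, which proves (3).
\end{proof}

\section{Construction of the links}

Take two disjoint disks in $S^3$, with boundaries $O$ and $O'$ and meridians
$t$ and $x$. Attach $2g$ bands to $O'$, with their feet placed so as to form an
orientable surface of genus $g$ with connected boundary, and so that the core
of the $j$th band reads $u_j$. Add $h$ right-handed full twists to each band,
where $h$ will be chosen shortly. We obtain a ribbon surface $\Sigma=D\cup F$,
where $D$ is a standard disk bounded by $O$ and $F$ has genus $g$. Write
$K=\partial F$ and $L=O\cup K$. By (R1), $\pi_1(B^4-\Sigma)=G$.

The $N$-fold cyclic cover of $B^4$ branched along $D$ is a 4-ball. Each $u_j$
has exponent sum zero in $t$, so the preimage $\wtilde F$ of $F$ consists of
$N$ copies of $F$. It is a ribbon surface with $N$ disks and $2gN$ bands, whose
cores read the words $u_{j,a}$. Thus $\pi_1(B^4-\wtilde F)=\wtilde G$. Write
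$\wtilde L=\partial\wtilde F$.

\begin{lem}\label{lem:sign}
For $h$ sufficiently large, $|\sigma(L)|=|\sigma(K)|=2g$ and
$|\sigma(\wtilde L)|=2gN$.
\end{lem}

\begin{proof}
Apply (R3) to each of the ribbon surfaces $\Sigma$, $F$ and $\wtilde F$. The
fundamental group of the double cover branched along the disks is the subgroup
of even words in the free product of the groups
$\langle x_i:x_i^2\rangle$, one for each disk. A band from the $i$th disk to
itself that reads $u$ has attaching circle $(x_ix_i^u)^{\pm1}$, up to
conjugacy. In all three cases $u$ is a product of conjugates of squares of
meridians and their inverses, so this circle is null-homotopic.

Hence the 2-handles give a basis for the second homology of the double branched
cover. A full twist in a band leaves the attaching circles unchanged and
changes the framing of its own handle by $\pm2$, with the same sign for all
bands. So the intersection matrix is $A\pm2hI$, with $A$ independent of $h$.
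For large $h$ it is definite. The signature is then, up to sign, the number of
bands, and Lemma~\ref{lem:Murasugi} identifies it with the signature of the
boundary link.
\end{proof}

Fix such an $h$. Let $M$ be the boundary of the exterior of $\wtilde F$ in
$B^4$. It is obtained from the exterior of $\wtilde L$ by gluing on $N$ copies
of $F\times S^1$, with $\partial F$ going to a 0-framed longitude and $S^1$ to
a meridian. Let $C$ be a constant for $M$ as in (S2). Fix an integer
\begin{equation}\label{eq:nu}
\nu>C+4gN,
\end{equation}
and let $J$ be the connected sum of $\nu$ right-handed trefoils. Nothing so far
depends on $k$.

Let $\eta_1,\ldots,\eta_{2g}$ be the linking circles of the bands of $\Sigma$.
Given $k$, choose a knot $\eta_0$ that reads $v_k$ and misses $O$, $O'$, the
bands, and small balls containing $\eta_1,\ldots,\eta_{2g}$. The exponent sum
of $t$ in $v_k$ is zero, so $\eta_0$ is null-homotopic in $S^3-O$. After
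crossing changes of $\eta_0$ with itself we may therefore assume that
$O\cup\eta$ is an unlink, where $\eta=\eta_0\cup\cdots\cup\eta_{2g}$. These
changes can be made along arcs that miss $O'$, the bands and the small balls,
so they do not affect the element that $\eta_0$ represents. Define
$$L_k=O_k\cup K_k=L(\eta,J).$$
A suitable $\eta_0$, together with spanning disks for the unlink, can be found
by exhaustive search. So a diagram of $L_k$ can be computed from $k$. The
linking number of $L_k$ is zero.

The infection takes place in balls that miss $O$. Hence $O_k$ is unknotted, and
the preimage of $K_k$ in the $N$-fold cover of $S^3$ branched along $O_k$ is
the $N$-component link
$$\wtilde L_k=\wtilde L(\wtilde\eta,J)\subset S^3,$$
where $\wtilde\eta$ is the preimage of $\eta$. The components of $\wtilde\eta$
are the linking circles of all the bands of $\wtilde F$, together with $N$
curves that read the translates of $v_k$. Since $v_k$ is a commutator, every
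component of $\eta$ has linking number zero with $O$ and with $K$, and every
component of $\wtilde\eta$ has linking number zero with each component of
$\wtilde L$. By Lemma~\ref{lem:sign},
\begin{equation}\label{eq:sign}
|\sigma(L_k)|=|\sigma(K_k)|=2g,\qquad|\sigma(\wtilde L_k)|=2gN.
\end{equation}

\section{Infection along a null-homotopic curve}

For slice disks the next proposition is a special case of the main theorem of
\cite{CFT}. The argument is local, and we give it for surfaces of any genus.

\begin{prop}\label{prop:null}
Let $\Sigma_*\subset B^4$ be a smooth surface with boundary $L_*$, and let
$\eta_0\subset S^3-L_*$ be an unknot that is null-homotopic in $B^4-\Sigma_*$.
Then, for any knot $J$, the link $L_*(\eta_0,J)$ bounds a locally flat surface
in $B^4$ homeomorphic to $\Sigma_*$.
\end{prop}

\begin{proof}
Let $\Delta\subset B^4-\Sigma_*$ be a properly immersed disk bounded by
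$\eta_0$, with $c$ transverse double points. Let $T$ be a regular neighborhood
of $\Delta$ that misses $\Sigma_*$, and let $Y$ be the closure of $B^4-T$. Then
$\partial T$ is the union of a tubular neighborhood of $\eta_0$ and
$\partial_+T=T\cap Y$.

The manifold $T$ is a kinky handle, and it has the following standard
description \cite{Cas}, \cite[Section~2]{F1}. It is the exterior of the standard
slice disks for a $c$-component unlink $U$. In this picture $\eta_0$ is an
unknot, and $U$ consists of untwisted Whitehead doubles of $c$ parallel
meridians of $\eta_0$. The 0-framing of $\eta_0$ in the picture agrees with its
0-framing in $\partial B^4$. Indeed, each is the framing for which $\Delta$ has
algebraic intersection number zero with a push-off.

Thus $U(\eta_0,J)$ is a Whitehead double of $c$ untwisted parallel copies of
$J$, and these copies form a boundary link. By Theorem~\ref{thm:Freedman},
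$U(\eta_0,J)$ bounds disjoint locally flat disks. Let $T'$ be their exterior.
Its boundary is the result of 0-surgery on $U(\eta_0,J)$, which is
$\partial_+T\cup E_J$. Put
$$B'=Y\cup_{\partial_+T}T'.$$
Then $\partial B'$ is the infection of $S^3$ along $\eta_0$, and
$\Sigma_*\subset Y\subset B'$ is a surface bounded by $L_*(\eta_0,J)$. It
remains to show that $B'$ is a ball.

The longitude of the unknot $\eta_0$ bounds a disk in $Y\cap S^3$. It is
identified with the meridian of $J$, so $\pi_1(E_J)$ has trivial image in
$\pi_1(B')$. In particular the longitude of $J$, which is the meridian of
$\eta_0$, is trivial in $\pi_1(B')$. This meridian normally generates
$\pi_1(Y)$, so $\pi_1(Y)$ has trivial image. Finally, $\pi_1(T')$ is normally
generated by the meridians of $U(\eta_0,J)$, and these lie in
$\partial_+T\subset Y$. By van Kampen's theorem, $B'$ is simply connected.

Since $\chi(T')=1-c=\chi(T)$, we have $\chi(B')=1$. A compact simply connected
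4-manifold with boundary $S^3$ and Euler characteristic 1 is contractible.
Hence $B'$ is homeomorphic to $B^4$ by \cite{F1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:links}(1)]
Infection along $\eta_1,\ldots,\eta_{2g}$ ties a copy of $J$ into each band of
$\Sigma$. It does not change the words read by the bands or by $\eta_0$. The
resulting link $L_*$ therefore bounds a ribbon surface $\Sigma_*$, homeomorphic
to $D\cup F$, with $\pi_1(B^4-\Sigma_*)=G$, and $\eta_0$ represents $v_k$ in
this group. If $k\in\A$, then $v_k=1$ by Proposition~\ref{prop:G}(2). Since
$L_k=L_*(\eta_0,J)$, Proposition~\ref{prop:null} applies.
\end{proof}

\section{The genus problem}

We begin with an algebraic lemma, which is a variant of the theorems of
Stallings \cite{St} and Dwyer \cite{Dw}. For a finitely generated group $\Pi$,
let $\Pi_m$ $(m\ge1)$ be its largest torsion-free nilpotent quotient of class
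at most $m$. Cohomology in the lemma has coefficients in $\que$.

\begin{lem}\label{lem:rigid}
Let $\Pi$ be a finitely generated group with $\dim H^2(\Pi)\le r<\infty$. Let
$R$ be a group, and let $f_m:R\to\Pi_m$ $(m\ge1)$ be homomorphisms compatible
with the projections $\Pi_{m+1}\to\Pi_m$. Suppose that $f_1$ induces an
isomorphism on $H^1$ and a map of rank at least $r$ on $H^2$. Then every
unipotent representation of $R$ factors through some $f_m$.
\end{lem}

\begin{proof}
Let $Z_m$ and $Z_m'$ be the kernels of the maps from $H^2(\Pi_m)$ to $H^2(\Pi)$
and to $H^2(R)$. We first show that they are equal.

A class in $Z_m$ defines a central extension of $\Pi_m$ by $\que$, to which the
projection $\Pi\to\Pi_m$ lifts. The extension is torsion-free and nilpotent of
class at most $m+1$, so the lift factors through $\Pi_{m+1}$. Composing with
$f_{m+1}$ gives a lift of $f_m$. Hence $Z_m\subset Z_m'$. Now $Z_m$ has
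codimension at most $r$. Since $f_1$ factors through $f_m$, the subspace $Z_m'$
has codimension at least $r$. So $Z_m=Z_m'$.

A unitriangular group over $\que$ is built from the trivial group by finitely
many central extensions
$$1\longrightarrow\que\longrightarrow U\longrightarrow\bar U\longrightarrow1.$$
By induction, it suffices to consider a homomorphism $\theta:R\to U$ whose
projection to $\bar U$ has the form $\bar\psi f_m$, for some
$\bar\psi:\Pi_m\to\bar U$. The pull-back of the extension class by $\bar\psi$
lies in $Z_m'$, because $\theta$ lifts $\bar\psi f_m$. It therefore lies in
$Z_m$. As in the previous paragraph, we obtain $\psi:\Pi_{m+1}\to U$ covering
$\bar\psi$. The homomorphisms $\psi f_{m+1}$ and $\theta$ differ by an element
of $H^1(R)$. This element comes from $H^1(\Pi_1)$, so we can alter $\psi$ to
get $\theta=\psi f_{m+1}$.
\end{proof}

We now suppose that $L_k$ bounds a surface $\Sigma'\subset B^4$ with
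$\chi(\Sigma')\ge2-2g$. Our aim is to show that $k\notin\B$.

\begin{lem}\label{lem:cover}
The link $\wtilde L_k$ bounds $N$ disjoint surfaces of genus $g$, one for each
component, in a compact oriented 4-manifold $W$ with the $\zed/2$-homology of a
point.
\end{lem}

\begin{proof}
We apply Lemma~\ref{lem:Murasugi} and \eqref{eq:sign} three times. If $\Sigma'$
were connected, we would have $b_1(\Sigma')\le2g-1<|\sigma(L_k)|$. So
$\Sigma'=D'\cup F'$, with $\partial D'=O_k$ and $\partial F'=K_k$, and the
total genus is at most $g$. Since $|\sigma(K_k)|=2g$, the surface $F'$ has
genus $g$, and $D'$ is a disk.

Let $W$ be the $N$-fold cyclic cover of $B^4$ branched along $D'$. As $N$ is a
power of 2, it has the $\zed/2$-homology of a point \cite{CaG}. Its boundary is
$S^3$, and the preimage $\wtilde F'$ of $F'$ is bounded by $\wtilde L_k$. If
$\wtilde F'$ has $n$ components, then
$$2gN=|\sigma(\wtilde L_k)|\le b_1(\wtilde F')=n+N(2g-1).$$
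Hence $n=N$, and each component is a copy of $F'$.
\end{proof}

Let $X$ be the exterior in $W$ of these $N$ surfaces, and let $\Pi=\pi_1(X)$.
By \eqref{eq:duality}, the meridians form a basis of $H_1(X;\que)$, and
\begin{equation}\label{eq:b2}
\dim H_2(X;\zed/2)=\dim H_2(X;\que)=2gN.
\end{equation}
Since $W$ is a rational homology ball, a trivialization of the normal bundle of
each surface induces the 0-framing on its boundary. So $\partial X$ is the
infection of the fixed manifold $M$ by $J$ along $\wtilde\eta$. In particular,
any homomorphism $\varphi$ from $\Pi$ to a nilpotent group induces a
homomorphism $\varphi_0$ on $\pi_1(M)$.

\begin{lem}\label{lem:kill}
If $\varphi$ is the projection $\Pi\to\Pi_m$, then $\varphi_0$ kills every
component of $\wtilde\eta$.
\end{lem}

\begin{proof}
A finitely generated torsion-free nilpotent group is residually a finite
2-group \cite{Gr}. So it is enough to prove the assertion for a homomorphism
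$\varphi:\Pi\to P$ to a finite 2-group.

The module $(\zed/2)[P]$ has a filtration of length $|P|$ with trivial factors
$\zed/2$. By \eqref{eq:b2}, it follows that $b_2(X_\varphi)\le2gN|P|$. Then
(S1) gives $|\rho(\partial X,\varphi)|\le4gN$, and (S2) gives
$$|\rho(\partial X,\varphi)-\rho(M,\varphi_0)|\le4gN+C.$$

On the other hand, $\sigma_J(\omega)\le0$ for all $\omega$, and
$\sigma_J(\omega)=-2\nu$ when $\omega$ has real part at most zero. If $d>1$ is
a power of 2, at least half of the $d$th roots of unity have real part at most
zero. So in (S3) no component of $\wtilde\eta$ contributes a positive amount,
and a component not killed by $\varphi_0$ contributes at most $-\nu$. By
\eqref{eq:nu} there can be no such component.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:links}(2)]
Keep the assumption that $L_k$ bounds $\Sigma'$. The projection $\Pi\to\Pi_m$
induces a homomorphism on $\pi_1(M)$, and hence on $\pi_1(S^3-\wtilde L)$. By
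Lemma~\ref{lem:kill} it kills the linking circles of all the bands of
$\wtilde F$. By (R2) it descends to a homomorphism
$$f_m:\wtilde G\longrightarrow\Pi_m.$$
These homomorphisms are compatible as $m$ varies. One of the components of
$\wtilde\eta$ represents $v_k$, so $f_m(v_k)=1$ for every $m$.

We check the hypotheses of Lemma~\ref{lem:rigid} with $R=\wtilde G$ and
$r=2gN$. The group $H^2(\Pi;\que)$ embeds in $H^2(X;\que)$, so its dimension is
at most $r$. The map $f_1$ takes the generators $x_a$ to the meridians, so it
is an isomorphism on first rational homology. The relators of $\wtilde G$ give
$r$ Pontrjagin products in $H_2(\wtilde G;\que)$. Their images in
$H_2(\Pi_1;\que)$ are the elements $x_a\wedge u_{j,a}$, which are linearly
independent by Proposition~\ref{prop:G}(1). So $f_1$ has rank at least $r$ on
second rational homology, and therefore on cohomology.

It follows that every unipotent representation of $\wtilde G$ factors through
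some $f_m$, and so kills $v_k$. By Proposition~\ref{prop:G}(3), $k\notin\B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A 2-component link with $g_4\le g$ has $\chi_4\ge2-2g$. So, by
Theorem~\ref{thm:links}, each of the sets
$$\{k:g_4(L_k)\le g\},\qquad\{k:\chi_4(L_k)\ge2-2g\}$$
contains $\A$ and misses $\B$. Hence neither is recursive.
\end{proof}

\subsection*{Remarks.}$\quad$

\begin{itemize}
\item[(1)] Adding a split unknot leaves $g_4$ unchanged and increases $\chi_4$
by 1. So both invariants are uncomputable for $n$-component links, for each
fixed $n\ge2$.

\item[(2)] The links $L_k$ all have a Seifert matrix in common, and their
groups have the same nilpotent quotients. Indeed, each is an infection of the
fixed link $L$ along curves of linking number zero.

\item[(3)] Part (2) of Theorem~\ref{thm:links} applies in particular to smooth
surfaces. Part (1) relies on Theorem~\ref{thm:Freedman} to deal with the double
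points of $\Delta$, and gives no smooth surface.

\item[(4)] The nilpotent quotients of the group of a connected surface in $B^4$
are cyclic. This is why the argument says nothing about knots, or about the
least genus of a connected surface bounded by a link.
\end{itemize}

We end with three questions.
\begin{itemize}
\item[(1)] \emph{Is the topological slice genus of a knot computable?}
We expect that it is not.
\item[(2)] \emph{Is the smooth 4-genus of a link computable?}
We expect that it is not.
\item[(3)] \emph{What is the least $g$ for which Theorem~\ref{thm:main} holds?
In particular, is it decidable whether a link is topologically slice?}
\end{itemize}

\end{document}
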